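# The degree of representation growth of arithmetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** An arithmetic group with the congruence subgroup property has $N^{\alpha+o(1)}$ irreducible representations of dimension at most $N$. Avni proved that $\alpha$ is rational. Its value was known only in types $A_1$ and $A_2$, and the general bounds were $1/15\le\alpha\le2$. We compute $\alpha$ for $\mathrm{SL}_4(\mathbb Z)$, $\mathrm{SL}_5(\mathbb Z)$, $\mathrm{Sp}_4(\mathbb Z)$ and $G_2(\mathbb Z)$. We prove that the growth is sublinear in every type except $A_1$ and $A_2$, and that all limit points of $\alpha$ in large rank lie in $[1/4,2/5]$.

## 1. Introduction

Let $\alpha(\Gamma)$ be the abscissa of convergence of $\zeta_\Gamma(s)=\sum_{\pi\in\operatorname{Irr}\Gamma}(\dim\pi)^{-s}$. Let $\Phi$ be an irreducible root system of rank $r$, with $\kappa$ positive roots, Coxeter number $h=2\kappa/r$ and dual Coxeter number $h^\vee$. Put $d=r+2\kappa$.

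Let $\mathbf G$ be simply connected and absolutely almost simple, with absolute root system $\Phi$. An *arithmetic group of type $\Phi$* is a group $\mathbf G(O_S)$ over a number field, with finite congruence kernel. A *$p$-adic group of type $\Phi$* is a compact open subgroup of $\mathbf G(F)$, where $F/\mathbb Q_p$ is finite.

### Previous results

Avni [A] proved that $\alpha$ is rational for arithmetic groups, and remarked that his proof gives no hint of its value. Avni, Klopsch, Onn and Voll [AKOV2] proved that it is a constant $\alpha_\Phi$ depending only on $\Phi$, and posed the problem of determining it.

- The known values are $\alpha_{A_1}=2$ [LL] and $\alpha_{A_2}=1$ [AKOV1].
- Larsen and Lubotzky [LL] proved $\alpha_\Phi\ge1/15$.
- Aizenbud and Avni [AA1, AA2] proved that $\alpha_\Phi$ is bounded. The best bound, $\alpha_\Phi\le2$, is due to Budur [Bu] in type $A$ and to Herbig, Schwarz and Seaton [HSS] in general.
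- For $p$-adic groups, $2/h\le\alpha<2$ [LL, HSS]. Equality on the left was known in types $A_1$ and $A_2$ [J, AKOV1], for $\mathrm{SL}_4$ [Z], and for norm one groups of division algebras [LL].

### New results

**Theorem A.** We have
$$\alpha_{A_3}=\tfrac23,\qquad \alpha_{A_4}=\tfrac12,\qquad \alpha_{B_2}=\tfrac34,\qquad \alpha_{G_2}=\tfrac12 .$$
Every $p$-adic group of type $A_3$, $A_4$ or $B_2$ has $\alpha=2/h$.

**Theorem B.** For every $n\ge5$ and every prime $p$,
$$\frac14\le\frac{\lfloor n^2/4\rfloor}{n^2-1}\le\alpha(\mathrm{SL}_n(\mathbb Z_p))\le\frac25,
\qquad
\frac14\le\alpha(\mathrm{SL}_n(\mathbb Z))\le\frac25+\frac1{2n-2}.$$

**Theorem C.** If $\Phi\ne A_1,A_2$, then
$$\frac29\le\alpha_\Phi\le\min\Big\{\frac34,\ \frac{2h+8}{5h+2}+\frac1{2h^\vee-2}\Big\}.$$
As $r\to\infty$, we have $\ \frac14\le\liminf\alpha_\Phi\le\limsup\alpha_\Phi\le\frac25$.

The constant $3/4$ is sharp. The results give $\alpha(\mathrm{SL}_n(\mathbb Z))=2/(n-1)$ for $n=3,4,5$, and show that this formula fails for all $n\ge10$. We do not determine $\alpha_\Phi$ for all $\Phi$. We expect the limit in large rank to be $1/4$, but do not prove this.

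### Method

The earlier general upper bounds come from rational singularities of representation varieties of surface groups. These see $\zeta_\Gamma$ only at even integers, so they cannot give a uniform bound below $2$.

We treat the local zeta function as a height zeta function on an equivariant compactification of the Lie algebra $\mathfrak g$, in the spirit of [CT]. The boundary divisor responsible for the abscissa satisfies a stability inequality. A Kempf–Ness argument [KN] turns it into a "balanced" pair of subalgebras of $\mathfrak g[\epsilon]/(\epsilon^2)$ (§3). We encode this pair by a loop of orthonormal frames of $\mathfrak g$, using the Beurling–Lax construction as in [PS]. A Casimir identity going back to Kostant [Ko] then bounds the abscissa (§§4–5).

The lower bound (§6) refines the block matrix construction of [LL]. The passage to arithmetic groups (§7) uses Avni's decomposition trees.

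## 2. A geometric exponent

Let $\mathfrak g$ be a Lie algebra of absolute type $\Phi$ over a field of characteristic zero, with adjoint group $G$ and Killing form $B$. Put $\mathfrak d=\mathfrak g\oplus\epsilon\mathfrak g$ with $\epsilon^2=0$, and let $\operatorname{pr}:\mathfrak d\to\mathfrak g$ be the projection. The Lie algebra $\mathfrak d$ carries the invariant form
$$\langle u_0+\epsilon u_1,v_0+\epsilon v_1\rangle=B(u_0,v_1)+B(u_1,v_0).$$

The group $\mathcal G=(G\times\mathbb G_m)\ltimes\mathfrak g$ acts on $\mathfrak g$ by conjugations, dilations and translations. Let $t:\mathcal G\to\mathbb G_m$ be the projection. Then $\mathfrak d=\operatorname{Lie}(\ker t)$, and $\mathcal G$ acts on it by the adjoint action. Dilations scale $\epsilon\mathfrak g$, and translation by $X$ acts as $1+\epsilon\operatorname{ad}X$.

The stabilizer of $X\in\mathfrak g$ in $\mathfrak d$ is the Lagrangian subalgebra
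$$L_X=\{Y+\epsilon[X,Y]:Y\in\mathfrak g\}.$$
Fix $0\ne\Omega(0)\in\bigwedge^d\mathfrak g$ and put $\Omega(X)=\bigwedge^d(1+\epsilon\operatorname{ad}X)\,\Omega(0)$. This is a Plücker vector of $L_X$. Its coordinates are the minors of $\operatorname{ad}X$ of all sizes, and $\Omega(\gamma X)=\gamma\Omega(X)$ for $\gamma\in\mathcal G$.

By equivariant resolution of singularities, there is a smooth projective $\mathcal G$-equivariant compactification $\overline{\mathfrak g}$ of $\mathfrak g$ on which $X\mapsto L_X$ extends to a morphism, and whose boundary $\Delta=\bigcup E_i$ has simple normal crossings. Let $a_i+1$ and $b_i>0$ be the orders of the poles along $E_i$ of the volume form $dX$ and of $\Omega$. Define
$$g=\max_i a_i/b_i,\qquad \beta=2g-2,\qquad \delta=1-1/g .$$
Over $\mathbb C$, the number $g$ is the infimum of the $u$ for which $\int_{\mathfrak g}\|\Omega\|^{-2u}$ converges. Hence $\beta$ depends only on $\Phi$. Since $\deg\Omega\le2\kappa$, we have $g\ge d/2\kappa$, that is, $\beta\ge2/h$.

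Now let the field be $p$-adic. Fix a lattice $\Lambda\subset\mathfrak g$ and a nontrivial additive character $\psi$, trivial on the integers. View $X\in\mathfrak g$ as the character $\psi B(X,\cdot)$ of $\Lambda$. Let $H(X)$ be the index of the radical of the alternating form $\psi B(X,[\cdot,\cdot])$ on $\Lambda$. Elementary divisors give $H(X)\asymp\|\Omega(X)\|$. Maximal isotropic subgroups of $\Lambda$ have index $H(X)^{1/2}$.

After multiplying $\Lambda$ by a large power of $p$, the orbit method [Ho, J, AKOV1] gives
$$\zeta_{\exp\Lambda}(s)=\sum_{X\in\widehat\Lambda}H(X)^{-1-s/2}.$$
The abscissa is a commensurability invariant. So for every $p$-adic group of type $\Phi$ it is the abscissa of $\int_{\mathfrak g}H(X)^{-1-s/2}dX$. Local coordinates on $\overline{\mathfrak g}$, and the bound $\deg\Omega\le2\kappa$, give
$$2/h\le\alpha\le\beta. \tag{2.1}$$

Our main task is to prove the following.

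**Theorem D.** For every $\Phi$, we have $\beta\le\dfrac{2h+8}{5h+2}$. In types $A_r$, $B_2$ and $G_2$, we have $\beta\le\max\{2/h,\,2/5\}$.

## 3. An extremal divisor gives a balanced triple

In §§3–5 the field is $\mathbb C$. Fix a compact real form of $\mathfrak g$, and let $u\mapsto u^*$ be the antilinear involution equal to $-1$ on it. Then $(u,v)=B(u,v^*)$ is a Hermitian inner product. Extend it to $\mathfrak d$ as an orthogonal sum.

For a subspace $S\subset\mathfrak d$, let $P_S$ be the Hermitian projection onto $S$, and let $S^\perp$ be its annihilator for $\langle\,,\rangle$. Hermitian complements are written with $\ominus$. Put $\Pi=P_{\epsilon\mathfrak g}$.

**Definition.** A *balanced triple* consists of subalgebras $L\subset N\subset\mathfrak d$ and $R=R^*\subset\mathfrak g$ such that:

- **(B1)** $L=L^\perp$, $[N,L]\subset L$, and $U=\operatorname{pr}N$ consists of nilpotent elements;
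- **(B2)** $[R,N]\subset L$ and $B(R,U)=0$;
- **(B3)** $\operatorname{tr}\big((gP_L-P_N)\operatorname{ad}v\big)=0$ for all $v\in\mathfrak d$.

The algebra $R$ is reductive. The algebra $U$ lies in the nilradical of a Borel subalgebra, so $B(U,U)=0$. Writing $\mathfrak z(\cdot)$ for the centre, we put
$$c=\dim N/L,\qquad x=\operatorname{tr}(P_N-P_L)\Pi,\qquad y=\operatorname{tr}(1-P_N)\Pi,$$
$$z=\dim\mathfrak z(R),\qquad \rho=\dim[R,R].$$

**Proposition 3.1.** There is a balanced triple with $R\ne\mathfrak g$ such that
$$\delta(d-\rho)\le x+\delta y+z, \tag{3.1}$$
and such that a Cartan subalgebra of $R$ is the centre of a Levi subalgebra of $\mathfrak g$.

*Proof.* For a subspace $S$ and $\gamma\in\mathcal G$, put $\|S\|_\gamma=\|\gamma v\|/\|v\|$, where $0\ne v\in\det S$.

**Step 1: a stability inequality.** Choose $E=E_i$ with $a_i=gb_i$, and a general point $\xi\in E$. Let $\widetilde N$ be its stabilizer in $\operatorname{Lie}\mathcal G$. Put $N_1=\widetilde N\cap\mathfrak d$ and $L_1=L_\xi$. By continuity, $L_1$ is a Lagrangian subalgebra contained in $N_1$. By equivariance, it is an ideal of $N_1$. Since $b_i>0$, we have $\operatorname{pr}L_1\neq\mathfrak g$. We claim that
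$$\|N_1\|_\gamma\ll\|L_1\|_\gamma^{\,g}\qquad(\gamma\in\mathcal G). \tag{3.2}$$

Put a Hermitian metric on $T=T_{\overline{\mathfrak g}}(-\log\Delta)$, and view $dX$ as a rational section of $\det T^*$. By the definition of $g$, the function $\|dX\|/\|\Omega(X)\|^g$ extends continuously to $\overline{\mathfrak g}$. It is therefore bounded, and it is nonzero at $\xi$. Fix $0\ne\upsilon\in\det T_\xi$. Comparing the values at $\gamma\xi$ and $\xi$ gives
$$|t(\gamma)|^d\ll\|\gamma\upsilon\|\,\|L_1\|_\gamma^{\,g}. \tag{3.3}$$

We now bound $\|\gamma\upsilon\|$. The line bundle $\det T|_E$ is canonically the determinant of the logarithmic tangent bundle of $E$. By Rosenlicht's theorem, there is a dominant invariant rational map $E\dashrightarrow Y$, with $Y$ projective, that separates general orbits. Resolve it equivariantly to a morphism $E'\to Y$, so that the inverse image $\Delta'$ of the boundary of $E$ has simple normal crossings.

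Apply generic smoothness to $E'$ and to the strata of $\Delta'$. It shows that $T_{E'}(-\log\Delta')$ surjects onto the tangent space of $Y$ along the whole fibre through $\xi$. This fibre is compact, and $\mathcal G$ acts trivially on the quotient bundle. Let $T'$ be the kernel. Logarithmic vectors on $E'$ map to logarithmic vectors on $E$, so
$$\|\gamma\upsilon\|\ll\|\gamma\upsilon'\|\qquad\text{for a fixed }0\ne\upsilon'\in\det T'_\xi.$$
The action defines an equivariant bundle map $\operatorname{Lie}\mathcal G\to T'$. It is bounded, and at $\xi$ it is onto with kernel $\widetilde N$. Since $\det\operatorname{Ad}\gamma=t(\gamma)^d$, we obtain
$$\|\gamma\upsilon'\|\ll|t(\gamma)|^d/\|\widetilde N\|_\gamma .$$
Finally $\|\widetilde N\|_\gamma\gg\|N_1\|_\gamma$, because $\mathcal G$ acts trivially on $\operatorname{Lie}\mathcal G/\mathfrak d$. Together with (3.3), this proves (3.2).

**Step 2: semisimple elements of $L_1$.** Let $v\in L_1$. After conjugation in $G\ltimes\mathfrak g$, assume that its semisimple part $v_s$ lies in $\mathfrak g$. Let $\mathfrak m$ be the centralizer of $v_s$ in $\mathfrak g$. We claim that
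$$\mathfrak z(\mathfrak m)\subset L_1. \tag{3.4}$$
In particular $v_s\in L_1$.

Choose $X_j\to\xi$ and $v_j=Y_j+\epsilon[X_j,Y_j]\to v$. The operator $\operatorname{ad}v$ is invertible on $\mathfrak d/\mathfrak m[\epsilon]$. By the implicit function theorem, after conjugating by elements tending to $1$ we may assume $v_j\in\mathfrak m[\epsilon]$. For large $j$, the operator $\operatorname{ad}Y_j$ is invertible on $\mathfrak g/\mathfrak m$, so $X_j\in\mathfrak m$. Thus $\mathfrak z(\mathfrak m)\subset L_{X_j}$, and (3.4) follows.

**Step 3: removing the reductive part.** The algebra $N_1$ is algebraic. Write $N_1=R_1\oplus N^u$, where $R_1$ is reductive and $N^u$ is the Lie algebra of the unipotent radical. Moving $\xi$ in its orbit, we may assume $R_1=R_1^*\subset\mathfrak g$. The algebra $U=\operatorname{pr}N^u$ is an ideal of $R_1+U$ consisting of nilpotent elements. Hence $B(U,R_1+U)=0$.

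Let $R\subset R_1$ be the image of $L_1$ modulo $N^u$. It is an ideal, so it is spanned by semisimple elements. By Step 2, each of these lifts to a semisimple element of $L_1$, to which it is conjugate under $\exp N^u$. Therefore
$$L_1=R\oplus L^u,\qquad L^u=L_1\cap N^u .$$
If $v\in\mathfrak z(R)$, then $v$ commutes with $v^*$, so the two have the same centralizer. Thus (3.4) gives $R=R^*$. Applying (3.4) to a general element of a Cartan subalgebra of $R$ gives the last assertion of the proposition.

Put
$$L_0=L^u\oplus\epsilon R,\qquad N_0=N^u+\epsilon R .$$
The space $L_0$ is Lagrangian because $B(R,U)=0$. Also $\epsilon U\subset L_1^\perp=L_1$, so $[\epsilon R,N^u]\subset\epsilon U\subset L^u$. It follows that $(L_0,N_0,R)$ satisfies (B1) and (B2). Let $z_1=\dim(N^u\cap\epsilon R)$. Since $[R,N_1]\subset L_1$ and $L_1\cap\epsilon R=0$, we have $z_1\le z$.

Let $\mathcal C$ be the centralizer of $R_1$ in $\mathcal G$. For $\gamma\in\mathcal C$, the space $\gamma N^u$ is Hermitian-orthogonal to $R_1$. The space $\gamma L^u$ is Hermitian-orthogonal to $\epsilon R$, because $\gamma L_1$ is a Lagrangian containing $R=R^*$. Writing $t=t(\gamma)$, we get
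$$\|L_0\|_\gamma=|t|^{\dim R}\|L_1\|_\gamma,\qquad \|N_0\|_\gamma\ll|t|^{\dim R-z_1}\|N_1\|_\gamma .$$

**Step 4: a critical point.** By (3.2) and Step 3, the function
$$g\log\|L_0\|_\gamma-\log\|N_0\|_\gamma-\big((g-1)\dim R+z_1\big)\log|t(\gamma)|$$
is bounded below on $\mathcal C$. A right-invariant metric on $\mathcal C$ is complete, so the gradient tends to zero along some sequence $\gamma_j$. Pass to a subsequence along which $\gamma_jL_0\to L$ and $\gamma_jN_0\to N$. Conditions (B1) and (B2) persist in the limit.

The derivative of $\log\|S\|_{\exp(uA)\gamma}$ at $u=0$ is $\operatorname{Re}\operatorname{tr}(P_{\gamma S}A)$. Hence (B3) holds for all $v$ centralizing $R_1$. Since $L$ and $N$ are $R_1$-stable, the linear form in (B3) is invariant under the compact form of $R_1$. It therefore vanishes on all of $\mathfrak d$.

Differentiation along the dilations gives
$$g(d-x-y)-(d-y)=(g-1)(\rho+z)+z_1 .$$
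Divide by $g$ and use $z_1\le z$ to obtain (3.1). ∎

## 4. An inequality for balanced triples

In this section $(L,N,R)$ is any balanced triple, for any real parameter $g>1$, and $\delta=1-1/g$.

### 4.1 A loop of orthonormal frames

Let $w$ be the coordinate on the unit circle, which carries its probability measure. Identify $\mathfrak d$ with $\mathfrak g\oplus w\mathfrak g\subset L^2(S^1,\mathfrak g)$. For $S\subset\mathfrak d$, let $\widehat S$ be the closed span of $S$ and the spaces $w^m\mathfrak g$ with $m\ge2$. Since $B(U,U)=0$, we have $\epsilon U\subset N^\perp$. Thus
$$\widehat N\supset\widehat L\supset\widehat{N^\perp}\supset w\widehat N .$$
Define
$$W_-=N\ominus L,\qquad W_+=L\ominus N^\perp,\qquad W_0=\widehat{N^\perp}\ominus w\widehat N,$$
and let $W=\widehat N\ominus w\widehat N$ be their sum. Choose an orthonormal basis $\mathcal B$ of $W$ adapted to this decomposition.

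Put $C=\mathfrak d\ominus N$. Then
$$P_W=P_{\mathfrak g}-P_C+wP_Cw^{-1}. \tag{4.1}$$
So $W$ has dimension $d$ and consists of polynomials of degree at most $2$. Write $u\otimes\bar v$ for the operator $(\,\cdot\,,v)u$ on $\mathfrak g$. In terms of kernels, (4.1) reads
$$\sum_{v\in\mathcal B}v(w)\otimes\overline{v(w')}=1-(1-w\overline{w'})\sum_u u(w)\otimes\overline{u(w')}, \tag{4.2}$$
where $u$ runs over an orthonormal basis of $C$. Setting $w'=w$ shows that **$\{v(w):v\in\mathcal B\}$ is an orthonormal basis of $\mathfrak g$ for every $w\in S^1$.**

Consider the antiunitary involution $v^\dagger(w)=w\,v(w)^*$. On $\mathfrak d$ we have $\langle u,v\rangle=(u,v^\dagger)$, so $\widehat S^{\,\dagger}=L^2\ominus\widehat{S^\perp}$. It follows that
$$W_\pm^\dagger=W_\mp,\qquad wW_0^\dagger=W_0. \tag{4.3}$$

Set $\sigma(v)=\pm1$ and $\nu(v)=1$ on $W_\pm$. Set $\sigma(v)=0$ and $\nu(v)=2$ on $W_0$. With $D=w\,\partial/\partial w$, define operators $f(w)$ and $\phi(w)$ on $\mathfrak g$ by
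$$f(w)v(w)=\sigma(v)v(w),\qquad \phi(w)v(w)=\big((\nu(v)-2D)v\big)(w)\qquad(v\in\mathcal B).$$

By (4.3) and pointwise orthonormality, $B(u(w),v(w))$ is a constant multiple of $w$ on $W_\pm\times W_\mp$. It is a constant multiple of $w^2$ on $W_0\times W_0$, and it vanishes on all other pairs of summands. Hence $f(w)$ and $\phi(w)$ are skew with respect to $B$.

We use the Hilbert–Schmidt inner product on operators, integrated over the circle for operator-valued functions. Then
$$(f,\phi)=4x-2c,\qquad \|\phi\|^2=2c+8y. \tag{4.4}$$
Indeed, $\operatorname{tr}P_{W_-}D=x$, and $\operatorname{tr}P_{W_+}D=c-x$ by (4.3). This gives the first formula. By (4.1), the degree two coefficients of the basis of $W_0$ have total squared norm $y$. By (4.3), so do the degree zero coefficients. This gives the second.

**Lemma 4.1.** For every $w$, the operator $f(w)+\delta\phi(w)$ is orthogonal to $\operatorname{ad}\mathfrak g$.

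*Proof.* For $S=L,N$, put $A_S(w)=\sum u(w)\otimes\overline{u(w)}$, summed over an orthonormal basis of $\mathfrak d\ominus S$. Since $\operatorname{ad}v$ is traceless on $\mathfrak d$, condition (B3) says that
$$\int\operatorname{tr}\big((gA_L-A_N)(w)\operatorname{ad}(v_0+wv_1)\big)=0\qquad(v_0,v_1\in\mathfrak g).$$
The function $gA_L-A_N$ is a Hermitian trigonometric polynomial of degree at most one. So it is pointwise orthogonal to $\operatorname{ad}\mathfrak g$.

Apply $D$ to (4.2) and set $w'=w$. This gives $A_N(w)v(w)=(Dv)(w)$. Therefore
$$A_N=\tfrac12(2-f^2-\phi),\qquad A_L=A_N+\tfrac12(f^2-f).$$
The $B$-skew part of $gA_L-A_N$ is $-\frac g2(f+\delta\phi)$. The symmetric part is automatically orthogonal to $\operatorname{ad}\mathfrak g$. ∎

### 4.2 The Cartan three-form

Let $\eta(u_1,u_2,u_3)=B(u_1,[u_2,u_3])$. For a $B$-skew operator $S$, put
$$\partial S=\eta(S\cdot,\cdot,\cdot)+\eta(\cdot,S\cdot,\cdot)+\eta(\cdot,\cdot,S\cdot).$$
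Give trilinear forms the tensor product inner product, and let $\pi$ be the orthogonal projection of operators onto $\operatorname{ad}\mathfrak g$. Then
$$(\partial S,\partial S')=3(S,S')-3(\pi S,\pi S'). \tag{4.5}$$

To see this, use an orthonormal basis $(u_i)$ of the compact form. Its structure constants $c_{ijk}$ are real and alternating, and $\sum_{j,k}c_{ijk}c_{i'jk}$ is the identity matrix. So the three diagonal terms give $3(S,S')$. In each cross term, skewness of $S$ allows us to antisymmetrize $\sum_kc_{i'jk}c_{ij'k}$ in $i,i'$. By the Jacobi identity, the result is proportional to $\sum_kc_{ii'k}c_{jj'k}$. The operators $\operatorname{ad}u_k$ are orthonormal, so the cross terms add up to a constant times $(\pi S,\pi S')$. The constant is $-3$, because $\partial$ kills $\operatorname{ad}\mathfrak g$.

Define a finite measure $\mu$ on $\mathcal B^3\times\mathbb Z$ by
$$\mu(v_1,v_2,v_3;m)=\big|\text{coefficient of }w^m\text{ in }\eta(v_1(w),v_2(w),v_3(w))\big|^2 .$$
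Since $\|\operatorname{ad}u\|=\|u\|$, each $v\in\mathcal B$ has mass $1$ in each of the three slots. The total mass is $d$. On this space define
$$\ell=\sum_i|\sigma(v_i)|,\qquad \sigma=\sum_i\sigma(v_i),\qquad \tau=\sum_i\nu(v_i)-2m=6-\ell-2m .$$
Thus $\int\ell\,d\mu=6c$. In the moving frame, the coefficients of $\partial f$ and $\partial\phi$ are those of $\eta$ multiplied by $\sigma$ and $\tau$ respectively. Lemma 4.1, (4.5) and Parseval's identity give
$$3(f+\delta\phi,\phi)=\int(\sigma\tau+\delta\tau^2)\,d\mu,\qquad 3\|\phi\|^2\ge\int\tau^2\,d\mu .$$
By (4.4), $12(x+\delta y)=(6-3\delta)c+3(f+\delta\phi,\phi)-\frac32\delta\|\phi\|^2$. Consequently
$$12(x+\delta y)\le\int\Psi\,d\mu,\qquad \Psi=\Big(1-\frac\delta2\Big)\ell+\sigma\tau+\frac\delta2\tau^2. \tag{4.6}$$

**Lemma 4.2.** The following hold on the support of $\mu$.

| $\ell$ | $\tau$ | $\Psi$ |
|---|---|---|
| $0$ | $0$ or $\pm2$ | $\le2\delta$ |
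| $1$ | $\pm1$ | $\le2$ |
| $2$ | $0$ | $=2-\delta$ |
| $3$ | $-\operatorname{sign}\sigma$ | $\le2-\delta$ |

Moreover, the set $\{\ell=\tau=0\}$ has mass at least $3z+\rho$.

*Proof.* The distribution of $(\ell,\sigma,\tau)$ does not depend on the adapted basis. By (4.3), the map $v\mapsto w^{\nu(v)}v^*$ takes one adapted basis to another. So the distribution is symmetric under $(\sigma,\tau)\mapsto(-\sigma,-\tau)$.

The constant term of $\eta(v_1,v_2,v_3)$ vanishes, since $B(U,[U,U])=0$. The coefficient of $w$ is $\langle v_1,[v_2,v_3]\rangle$, computed in $\mathfrak d$ after reduction modulo $w^2$. It vanishes if some $v_i\in W_0$, because $\langle N^\perp,[N,N]\rangle=0$. It also vanishes if two of the $v_i$ lie in $W_+$, because $\langle[N,L],L\rangle=0$.

If $\ell\le2$, we get $m\ge2$, that is, $\tau\le2-\ell$. By symmetry $|\tau|\le2-\ell$. If $\ell=3$, we get $\tau\le1$, and $\tau\le-1$ when $\sigma>0$. Symmetry and the congruence $\tau\equiv\ell\pmod 2$ now give the middle column. The last column follows.

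By (B2), we have $wR\subset W_0$. The algebra $R=R^*$ preserves $W_0$ and kills $W_-$, hence also $W_+$. Take $v_1=wu$ with $u\in R$. Then $\eta(v_1,v_2,v_3)=wB([u,v_2],v_3)$. This vanishes unless $v_2,v_3\in W_0$, and then it is a multiple of $w^3$. Thus $\ell=\tau=0$ whenever some entry lies in $wR$.

Choose $\mathcal B$ to contain bases of $w\mathfrak z(R)$ and $w[R,R]$. The triples with $v_1\in w[R,R]$ have mass $\rho$. For each $i$, those with $v_i\in w\mathfrak z(R)$ have mass $z$. These four sets overlap in measure zero, since $[\mathfrak z(R),R]=0$. ∎

Put $M=\mu\{\ell\ge1\}$ and $M'=\mu\{\ell\ge2\}$. We have proved:

**Proposition 4.3.** We have $M\le d-3z-\rho$ and $6c\le M+2M'$, and
$$12(x+\delta y)\le2M-\delta M'+2\delta(d-M-3z-\rho).$$
In particular, $x+\delta y\le d/6$.

### 4.3 Two complements

Choose a $*$-stable Cartan subalgebra $\mathfrak a$ of $R$. Let $\mathfrak m$ be its centralizer in $\mathfrak g$, and put $\mathfrak q=\mathfrak g\ominus\mathfrak m$. For each simple factor $\mathfrak m_i$ of $\mathfrak m$, let $d_i$ be its dimension and $\kappa_i$ its number of positive roots. Write its Killing form as $j_iB|_{\mathfrak m_i}$.

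**Lemma 4.4.** Put $c_i=\operatorname{tr}(P_N-P_{N^\perp})P_{\mathfrak m_i}$. Then $\sum c_i=c$, $0\le c_i\le\kappa_i$, and
$$M\le\sum_i\big(j_id_i+6(1-j_i)c_i\big).$$
If $c=\sum\kappa_i$, then $\operatorname{pr}N^\perp\subset\mathfrak q$.

*Proof.* The spaces $W_\pm$ commute with $\mathfrak a$, so their constant terms lie in $U\cap\mathfrak m\subset[\mathfrak m,\mathfrak m]$. By (4.3), the coefficients of $w$ also lie in $[\mathfrak m,\mathfrak m]$. Again by (4.3), the $\mathfrak m_i$-components of the basis of $W_+\oplus W_-$ have total squared norm $2c_i$. Hence $\sum c_i=c$.

Since $U$ is $\mathfrak a$-stable, $P_{\mathfrak m_i}N$ is the projection of $U\cap\mathfrak m$. This is a subalgebra of nilpotent elements, so $\operatorname{tr}P_NP_{\mathfrak m_i}\le\kappa_i$. This gives $c_i\le\kappa_i$ and the last assertion.

Adapt $\mathcal B$ also to $\mathfrak m\oplus\mathfrak q$. A triple contributing to $M$ has either three entries in $\mathfrak m$, or one entry in $W_\pm$ and two in $\mathfrak q$. The first kind has mass at most $\sum j_id_i$. The second has mass $3\sum(1-j_i)\,2c_i$. ∎

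**Lemma 4.5.** Suppose that $\lambda=\lambda^*\in\mathfrak g$ commutes with $W_-$, and that $U$ lies in the sum of the eigenspaces of $\operatorname{ad}\lambda$ with non-negative eigenvalues. Then $[\lambda,U]=0$.

*Proof.* Condition (B3) gives $\operatorname{tr}(P_L\operatorname{ad}\lambda)=0$. Conjugation by $\dagger$ sends $P_L$, $\Pi$, $\operatorname{ad}\lambda$ to $1-P_L$, $1-\Pi$, $-\operatorname{ad}\lambda$. So this trace equals $2\sum_v([\lambda,\operatorname{pr}v],\operatorname{pr}v)$, summed over an orthonormal basis of $L$. Each term is non-negative. Hence $\lambda$ commutes with $\operatorname{pr}L$, and so with $U=\operatorname{pr}L+\operatorname{pr}W_-$. ∎

## 5. Proof of Theorem D

Take the triple of Proposition 3.1. Combining (3.1) with Proposition 4.3 gives
$$\delta\big(10(d-\rho)+6z+2M+M'\big)\le2M+12z.$$
Since $\beta=2\delta/(1-\delta)$, this says
$$\beta\le\frac{4M+24z}{10(d-\rho)-6z+M'}. \tag{5.1}$$
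Put $d'=d-\dim R>0$. As $M\le d'-2z$, we obtain
$$\beta\le\frac{2d'+8z}{5d'+2z}. \tag{5.2}$$
The centralizer of $\mathfrak z(R)$ is a Levi subalgebra of semisimple rank at most $r-z$. Its simple factors have Coxeter number at most $h$, so it has at most $h(r-z)$ roots. It contains $R$, so $d'\ge hz$. Thus (5.2) gives $\beta\le(2h+8)/(5h+2)$, the first assertion.

If $z=0$, then (5.2) gives $\beta\le2/5$.

If $c=0$, apply Lemma 4.5 to a Hermitian $\lambda$ that is positive on the nilradical of a Borel subalgebra containing $U$. It gives $U=0$, so $x=y=0$. Then (3.1) gives $\beta\le2z/d'\le2/h$.

We may therefore assume $z\ge1$ and $c\ge1$. Then $\mathfrak m$ is a proper, non-abelian Levi subalgebra with centre $\mathfrak a$. Put $k=\dim\mathfrak a$.

**Rank two.** Here $k=z=1$, $\rho=0$ and $\mathfrak m_1=\mathfrak{sl}_2$. Lemma 4.4 gives $M\le6-3j_1$. In type $B_2$ we have $j_1\in\{1/3,2/3\}$, so $M\le5$. By (5.1), $\beta$ is at most $48/74<2/3$ in type $A_2$, at most $44/94<1/2$ in type $B_2$, and at most $48/134<2/5$ in type $G_2$.

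**Type $A_3$.** If $k=1$, then $d'=14$ and (5.2) gives $\beta\le1/2$. If $k=2$, then $M\le9/2$, and $(z,\rho)$ is $(2,0)$ or $(1,3)$. In both cases (5.1) gives $\beta<1/2$.

**Type $A_{n-1}$ with $n\ge5$.** By (5.1), the bound $\beta\le2/5$ follows from
$$10(d-M)+M'\ge10\rho+66z. \tag{5.3}$$
Let $n_0,\dots,n_k$ be the block sizes of $\mathfrak m$, and put $a=n-k\ge2$. The roots of $R$ are differences of block coordinates on $\mathfrak a$, and they span a space of dimension $k-z$. Hence
$$\rho\le(k-z)(k-z+2). \tag{5.4}$$

We have $j_i=n_i/n$. Substituting $c_i\le\binom{n_i}2$ in Lemma 4.4 gives $d-M\ge\frac6n(e_2+e_3)$, where the $e_j$ are the elementary symmetric functions of the block sizes.

For the hook $(a,1^k)$ we have $6(e_2+e_3)=k(k+1)(3a+k-1)$. Every other partition of $n$ into $k+1$ parts has $a\ge3$ and is dominated by $(a-1,2,1^{k-1})$. By Schur concavity, its value of $e_2+e_3$ exceeds that of the hook by at least $k(a-2)$. Keeping the actual value of $c$ in the hook case, we get
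$$d-M\ge\frac kn\big((k+1)(3a+k-1)+6b\big), \tag{5.5}$$
where $b=\binom a2-c\ge0$ for the hook and $b=a-2\ge1$ otherwise.

*Case 1: $k\ge5$.* By (5.5), $d-M\ge k(k+2)$. By (5.4), $d-M-\rho\ge z(2k+2-z)\ge7z$. So (5.3) holds.

In the remaining cases $k\le4$. Then $\rho\le6(k-z)$, so the right side of (5.3) is at most $66k$.

*Case 2: $2\le k\le4$ and $b\ge1$.* We have $(3k-4)a+k^2-7k+5\ge0$, because $a\ge2$ and $a+k\ge5$. So (5.5) gives $d-M\ge7k$.

*Case 3: $k=1$ and $b\ge1$.* Here $d-M\ge6+6(b-1)/n$. This suffices when $b-1\ge n/10$, which includes all non-hooks. Otherwise $c=\binom{n-1}2-b$ with $b<1+n/10$, and
$$2M'\ge6c-M\ge2n^2-9n+13-6b\ge12 .$$
The last step uses $n\ge5$, and $b=1$ when $n\le10$. Thus $10(d-M)+M'\ge66$.

*Case 4: $k\le4$ and $b=0$.* The partition is the hook and $c=\binom a2$. By Lemma 4.4, $V=\operatorname{pr}N^\perp$ lies in $\mathfrak q$. It is an $\mathfrak a$-stable subalgebra, since $[N,N^\perp]\subset N^\perp$. Also $U\subset V+[\mathfrak m,\mathfrak m]$. We show that $V=0$.

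Draw an arrow between two blocks when $V$ contains a nonzero map from the first to the second. Suppose there is a simple directed cycle $i_0\to\dots\to i_l\to i_0$. We may assume that $i_1,\dots,i_l$ have size one. Iterated brackets give a nonzero $u\in V$ from $i_0$ to $i_l$. Take a nonzero $v\in V$ from $i_l$ to $i_0$. Then $vu\ne0$, so $0\ne[u,v]\in V\cap\mathfrak m$, a contradiction.

The graph is therefore acyclic, and some Hermitian $\lambda\in\mathfrak a$ is positive on $V$. Lemma 4.5 gives $V=0$.

Thus $U\subset\mathfrak m_1=\mathfrak{sl}_a$. Both $L$ and $N$ are the sum of $\epsilon(\mathfrak g\ominus\mathfrak m_1)$ and their intersection with $\mathfrak m_1[\epsilon]$. These intersections, together with $R=0$, form a balanced triple for $\mathfrak m_1$ with the same $g$, $x$ and $y$. Proposition 4.3 gives $x+\delta y\le(a^2-1)/6$. Since $6z+\rho\le6k\le n^2-a^2$, inequality (3.1) yields
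$$6\delta(d-\rho)\le a^2-1+6z\le d-\rho .$$
So $\delta\le1/6$, that is, $\beta\le2/5$. This proves Theorem D. ∎

## 6. Lower bounds

**Proposition 6.1.** Let $\mathfrak g$ be split over $\mathbb Q_p$. Let $\lambda$ be a cocharacter of the adjoint group, with weight spaces in $\mathfrak g$ of dimensions $d_i$, and let $k\ge1$ be an integer. The corresponding $p$-adic groups satisfy
$$\alpha\ge\frac{\sum_{i>0}d_i\min(i,\,2k-i)}{kd+\sum_{i>k}(i-k)d_i}.$$

*Proof.* Let $\Lambda$ be a Chevalley lattice adapted to $\lambda$, and let $K=G(\mathbb Z_p)$. Put $u=\sum_{i>0}id_i$ and $v=kd+\sum_{i>k}(i-k)d_i$.

The group $G$ has an anisotropic maximal torus $T$ [PR, Theorem 6.21]. Let $\mathcal U\subset\Lambda$ be the $K$-saturation of a nonempty compact open set of regular elements of $\operatorname{Lie}T$. It is open. Any element of $G(\mathbb Q_p)$ that carries a point of $\mathcal U$ into $\mathcal U$ lies in the compact set $K\,N_G(T)(\mathbb Q_p)\,K$.

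For $m\ge1$, the double coset $K\lambda(p)^mK$ contains $\gg p^{mu}$ cosets $\gamma K$. By the previous paragraph, the sets $p^{-2km}\gamma\,\mathcal U$ have bounded overlap. So their union has volume $\gg p^{m(2kd+u)}$.

For $X\in p^{-2km}\gamma\,\mathcal U$, the lattice $\Lambda\cap p^{km}\gamma\Lambda$ is isotropic, and it has index $p^{mv}$ in $\Lambda$. Hence $H(X)\le p^{2mv}$. The integral of $H^{-1-s/2}$ therefore diverges when $(2+s)v<2kd+u$. This is the stated bound. ∎

In types $A$, $C$ and $D$, use the grading with $d_2=0$ and largest $d_1$. In type $B_n$, use the stabilizer of a maximal isotropic subspace. In the exceptional types, use the coroot of the highest root.

| Type | $k$ | $(d_1,d_2)$ | Lower bound |
|---|---|---|---|
| $A_{n-1}$ | 1 | $(\lfloor n^2/4\rfloor,0)$ | $\lfloor n^2/4\rfloor/(n^2-1)$ |
| $B_n$ | 2 | $(n,\binom n2)$ | $n/(4n+2)$ |
| $C_n$ | 1 | $(\binom{n+1}2,0)$ | $(n+1)/(4n+2)$ |
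| $D_n$ | 1 | $(\binom n2,0)$ | $(n-1)/(4n-2)$ |
| exceptional | 1 | $(2h^\vee-4,1)$ | $(2h^\vee-4)/(d+1)$ |

The classical entries tend to $1/4$. All entries are at least $2/9$, except in types $B_2$, $B_3$ and $D_4$, where (2.1) gives $\alpha\ge1/3$.

## 7. Arithmetic groups

Let $r\ge2$, and let $\mathbf G$ be the simply connected Chevalley group of type $\Phi$. By [AKOV2, Theorems 1.1 and 1.4], $\alpha_\Phi$ is the abscissa of $\prod_p\zeta_{\mathbf G(\mathbb Z_p)}(s)$. In particular, the lower bounds of §6 apply to $\alpha_\Phi$.

**Theorem 7.1.** We have
$$\frac{r+1}\kappa\le\alpha_\Phi\le\max\Big\{\frac{r+1}{\kappa},\ \sup_{j\in\mathbb Z,\ j\ge2h^\vee-2}\frac{\lfloor\beta j\rfloor+1}{j}\Big\}.$$

Throughout this section $s>0$ is fixed and $p$ is large. Implied constants depend only on $\Phi$ and $s$.

### 7.1 Finite groups of Lie type

Let $\mathbf S$ be simply connected and absolutely almost simple over $\mathbb F_q$. In this subsection $r,\kappa,h,h^\vee$ refer to $\mathbf S$. For a Levi subsystem $J$, let $z_J$ be its corank and $u_J$ the number of positive roots outside it. Then
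$$\zeta_{\mathbf S(\mathbb F_q)}(s)-1\ll q^{-(h^\vee-1)s}+\sum_{J\text{ proper}}q^{z_J-u_Js}. \tag{7.1}$$
This is a standard consequence of Lusztig's Jordan decomposition [DM, Ch. 13]. In the dual group, there are $O(q^{z_J})$ semisimple classes whose connected centralizer has Levi envelope of type $J$. Each class accounts for $O(1)$ characters, of degree $\gg q^{u_J}$. For $z_J=0$, use the fact that nontrivial characters have degree $\gg q^{h^\vee-1}$ [LS].

Since $u_J\ge hz_J/2$, it follows that
$$\zeta_{\mathbf S(\mathbb F_q)}(s)\ll\max\{1,q^{r-\kappa s}\}. \tag{7.2}$$

By inspection of the Dynkin diagrams, every component of a proper Levi subsystem has Coxeter number at most $hr/(r+1)$. Hence $u_J\ge\kappa(z_J+1)/(r+1)$ for proper $J$. Also $h^\vee-1\ge\kappa/(r+1)$. By (7.1), the product $\prod_p\zeta_{\mathbf G(\mathbb F_p)}(s)$ converges for $s>(r+1)/\kappa$.

It diverges for smaller $s$, because $\mathbf G(\mathbb F_p)$ has $\gg p^r$ irreducible principal series representations of dimension $\ll p^\kappa$. This proves the lower bound in Theorem 7.1.

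### 7.2 Comparison with the Lie algebra, uniformly in $p$

Let $K=\mathbf G(\mathbb Z_p)$, let $K^1$ be its first congruence subgroup, and let $\Lambda=\mathfrak g(\mathbb Z_p)$. The Killing form identifies $\widehat\Lambda$ with $\mathfrak g(\mathbb Q_p)/\Lambda$.

**Lemma 7.2.** We have
$$\zeta_K(s)-\zeta_{K/K^1}(s)\ll\sum_{X\in\widehat\Lambda,\ X|_{p\Lambda}\ne1}H(X)^{-1-s/2}.$$

*Proof.* We use two results from [A, §3.3 and §5.2].

1. For pro-$p$ groups $K^1\subset V\subset K$, irreducible characters $\theta$ of $V$ correspond to coadjoint orbits in the dual of the Lie lattice $\mathfrak v=\log V$. The orbit of $\theta$ has size $\theta(1)^2$. The constituents of a restriction correspond to the orbits that meet the restricted orbit.
2. Let $V$ be the largest normal pro-$p$ subgroup of a group $K^1\subset I\subset K$, and let $\theta\in\operatorname{Irr}V$ be $I$-invariant. Let $I^+$ be generated by the pro-$p$ elements of $I$. Then
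$$\zeta_{I|\theta}(s):=\sum_{\chi\in\operatorname{Irr}(I|\theta)}\big(\chi(1)/\theta(1)\big)^{-s}\ll[I:I^+]\,\zeta_{I^+/V}(s).$$

**Reduction to one branch.** Define a *branch* as follows. Start with $I_{-1}=K$, $V_0=K^1$ and a nontrivial $\theta_0\in\operatorname{Irr}V_0$. Let $I_j$ be the stabilizer of $\theta_j$ in $I_{j-1}$. Let $V_{j+1}$ be the largest normal pro-$p$ subgroup of $I_j$, and choose $\theta_{j+1}\in\operatorname{Irr}(V_{j+1}|\theta_j)$.

A branch stabilizes at a triple $(I,V,\theta)$ as in (2), and its stabilizer in $K$ is $I$. By Clifford theory, the left side of the lemma is the sum over $K$-orbits of branches of
$$([K:I]\,\theta(1))^{-s}\zeta_{I|\theta}(s).$$

Each $X$ on the right also determines a branch, by taking $\theta_j$ to correspond to $X|_{\log V_j}$. The restriction of $\theta$ to $V_j$ is a multiple of $\theta_j$. So $X$ belongs to a given branch exactly when $X|_{\mathfrak v}$ lies in the orbit of $\theta$. Fix $\omega$ in that orbit. It suffices to prove
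$$\sum_{X|_{\mathfrak v}=\omega}H(X)^{-1-s/2}\gg[K:I]^{-1-s}\,\theta(1)^{-2-s}\,[I:I^+]\,\zeta_{I^+/V}(s). \tag{7.3}$$
Note that $I=I_\omega V$, where $I_\omega$ is the stabilizer of $\omega$.

**The semisimple part.** Let $\mathfrak i^+$ be the span of the logarithms of the pro-$p$ elements of $I$. By Nori's theorems [No, Theorems A and B], $\mathfrak i^+$ is a Lie lattice and $\mathfrak s=\mathfrak i^+/\mathfrak v$ is the Lie algebra of a semisimple group over $\mathbb F_p$. Moreover, $I^+/V$ is a central quotient of the group $\prod\mathbf S_i(\mathbb F_{q_i})$ of rational points of its simply connected cover.

For $\xi\in\widehat{\mathfrak s}$, let $H_{\mathfrak s}(\xi)$ be the index of the radical of $\xi([\cdot,\cdot])$. On the $i$-th simple factor, this index is $1$ at the trivial character and is always at most $q_i^{2\kappa_i}$. So (7.2) gives
$$\sum_\xi H_{\mathfrak s}(\xi)^{-1-s/2}\ge\prod_i\max\{1,q_i^{r_i-\kappa_is}\}\gg\zeta_{I^+/V}(s). \tag{7.4}$$

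Put $\mathfrak i_\omega=\{Y\in\mathfrak i^+:\omega([Y,\mathfrak v])=1\}$. It contains $\log u$ for every pro-$p$ element $u\in I_\omega$, because $[\log u,\mathfrak v]=(\operatorname{Ad}u-1)\mathfrak v$. Hence $\mathfrak i^+=\mathfrak v+\mathfrak i_\omega$.

If $X$ extends $\omega$, these two summands are orthogonal for $X([\cdot,\cdot])$. On $\mathfrak i_\omega$ the form descends to a two-cocycle on $\mathfrak s$. Since $p$ is large, this cocycle equals $\xi_X([\cdot,\cdot])$ for a unique $\xi_X\in\widehat{\mathfrak s}$. The radical of the form on $\mathfrak i^+$ therefore has index $\theta(1)^2H_{\mathfrak s}(\xi_X)$. Multiplying $X$ by a character of $\Lambda/\mathfrak v$ multiplies $\xi_X$ by its restriction. So each $\xi$ occurs exactly $[\Lambda:\mathfrak i^+]$ times.

**The toral part.** By [LP, Theorem 0.2], $I/V$ has an abelian $p'$-subgroup of order $\gg[I:I^+]$ that centralizes $I^+/V$. Lift it to a finite subgroup $A\subset I_\omega$ by the Schur–Zassenhaus theorem. Passing to a subgroup of bounded index, assume that $A$ lies in a maximal torus over $\overline{\mathbb Q}_p$.

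Let $\mathcal I\subset\operatorname{End}\Lambda$ be the image of the augmentation ideal of $\mathbb Z_p[A]$. As a ring it is a product of unramified extensions of $\mathbb Z_p$. Hence $\mathcal I^2=\mathcal I=\mathbb Q_p\mathcal I\cap\operatorname{End}\Lambda$. Put
$$\mathfrak t=\{Y\in\Lambda:\operatorname{ad}Y\in\mathcal I\}.$$
This is an abelian saturated sublattice. Let $e$ be its rank.

The group $\{\gamma\in\mathbf G:\operatorname{Ad}\gamma-1\in\overline{\mathbb Q}_p\mathcal I\}$ contains $A$ and has Lie algebra spanned by $\mathfrak t$. It is cut out of the maximal torus by those equalities among the roots and the trivial character that hold on $A$. So it has boundedly many components. Its identity component is an unramified torus of dimension $e$. Therefore
$$p^e\gg|A|\gg[I:I^+].$$

Since $A$ acts trivially on $\mathfrak s$ and fixes $\omega$,
$$[\mathfrak t,\mathfrak i^+]\subset\mathcal I\mathfrak i^+=\mathcal I^2\mathfrak i^+\subset\mathcal I\mathfrak v\subset\ker\omega .$$
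Thus $\mathfrak t$ lies in the radical of $X([\cdot,\cdot])$ on $\mathfrak i=\mathfrak i^++\mathfrak t$, for every extension $X$ of $\omega$.

An element of $\mathfrak t\cap\mathfrak i^+$ is central in $\mathfrak s$, so it lies in $\mathfrak v$. Its reduction modulo $p$ is both nilpotent and semisimple, hence zero. So $[\mathfrak i:\mathfrak i^+]=p^e$. Since $[\Lambda:\mathfrak i^+]\asymp[K:I^+]$, we get $[\Lambda:\mathfrak i]\ll[K:I]$.

**Conclusion.** A maximal isotropic subgroup of $\mathfrak i$ is isotropic in $\Lambda$. Hence $H(X)\le[\Lambda:\mathfrak i]^2\theta(1)^2H_{\mathfrak s}(\xi_X)$. The left side of (7.3) is therefore at least
$$p^e\,[\Lambda:\mathfrak i]^{-1-s}\,\theta(1)^{-2-s}\sum_\xi H_{\mathfrak s}(\xi)^{-1-s/2}.$$
Now (7.4) gives (7.3). ∎

### 7.3 Proof of Theorem 7.1

For large $p$ we have $H(X)=\|\Omega(X)\|_p$, and the data $(\overline{\mathfrak g},\Delta,dX,\Omega)$ have good reduction. We integrate over residue discs as in [De]. The set of points with orders of contact $n_i$ along the $E_i$ has volume $\ll p^{\sum n_ia_i}$, and $H=p^{\sum n_ib_i}$ on it.

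If $\sum n_ib_i=2j$, then the integer $\sum n_ia_i$ is at most $2j+\lfloor\beta j\rfloor$. Hence
$$\#\{X\in\widehat\Lambda:H(X)=p^{2j}\}\ll j^d\,p^{2j+\lfloor\beta j\rfloor}.$$

For every nonzero $Y\in\mathfrak g(\mathbb F_p)$, the rank of $\operatorname{ad}Y$ is at least $2h^\vee-2$, the dimension of the minimal nilpotent orbit. If $X|_{p\Lambda}\ne1$, then $\|X\|\ge p^2$, so $H(X)\ge p^{2(2h^\vee-2)}$. Lemma 7.2 now gives
$$\zeta_K(s)-\zeta_{K/K^1}(s)\ll\sum_{j\ge2h^\vee-2}j^d\,p^{\lfloor\beta j\rfloor-sj}.$$

Let $s_0$ be the upper bound in Theorem 7.1, and let $s>s_0$. Each exponent is at most $-1-(s-s_0)j$, so the sum over all large $p$ converges. By §7.1, so does $\sum_p(\zeta_{K/K^1}(s)-1)$. The finitely many remaining Euler factors converge by (2.1), since $s_0\ge\beta$. ∎

### 7.4 Proofs of Theorems A, B and C

The $p$-adic assertions follow from (2.1), Theorem D and §6. For arithmetic groups, insert Theorem D into Theorem 7.1.

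| $\Phi$ | $(r+1)/\kappa$ | Bound on $\beta$ | $2h^\vee-2$ |
|---|---|---|---|
| $A_3$ | $2/3$ | $1/2$ | $6$ |
| $B_2$ | $3/4$ | $1/2$ | $4$ |
| $A_4$ | $1/2$ | $2/5$ | $8$ |
| $G_2$ | $1/2$ | $2/5$ | $6$ |

In the first two rows, $\frac12+\frac1{2h^\vee-2}=\frac{r+1}\kappa$. In the last two, use the inequality $\lfloor2j/5\rfloor+1\le j/2$, which holds for all integers $j\ge6$. So the two bounds in Theorem 7.1 agree in each row. This proves Theorem A.

In general, the supremum in Theorem 7.1 is at most $\beta+1/(2h^\vee-2)$. The number $(r+1)/\kappa=\frac2h(1+\frac1r)$ does not exceed the upper bounds stated in Theorems B and C.

It remains to bound the supremum by $3/4$. Every type other than $A_1$, $A_2$ and those in the table has $h\ge6$ and $h^\vee\ge4$. Then $\beta\le5/8$ and $j\ge6$, and $\lfloor5j/8\rfloor+1\le3j/4$ for all such $j$.

The lower bounds were proved in §6. ∎
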